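\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newcommand{\G}{\mathbb{G}}
\newcommand{\Gh}{\widehat{\mathbb{G}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ot}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Irr}{\mathrm{Irred}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Mor}{\mathrm{Mor}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\ev}{\mathrm{ev}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}

\begin{document}

\title{\normalsize{\textbf{HYPERBOLIC DISCRETE QUANTUM GROUPS\\ WITH KAZHDAN'S PROPERTY $T$}}}
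\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Gromov hyperbolic discrete quantum groups with property $T$ which are not commensurable with any discrete group, bicrossed product or $q$-deformation. They are obtained by gluing finite Heisenberg groups along an expander graph. They are weakly amenable, their second $L^{2}$-Betti number is non-zero, and their von Neumann algebras are strongly solid $\mathrm{II}_{1}$ factors. For every $n$ we obtain $n$ pairwise non-commensurable examples sharing one von Neumann algebra. This algebra is the factor of a hyperbolic group, but none of the examples is a twist of a group.
\end{abstract}

\section{Introduction}

Two classical sources of groups with property $T$ are higher rank and negative curvature. The first gives the lattices in higher rank simple groups. The second gives the cocompact lattices in $Sp(n,1)$, many random groups \cite{Zuk} and many triangles of finite groups \cite{CCKW}. It is the second source which makes property $T$ an abundant phenomenon. In \cite{Fima}, Fima defined property $T$ for discrete quantum groups and related it to the property $T$ of Connes and Jones \cite{CJ}. He obtained the first examples which are not groups by twisting the comultiplication of $SL_{2n+1}(\Z)$ along a finite subgroup.

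Examples which are further from groups have been hard to find. Bicrossed products with property $T$ were constructed by Fima, Mukherjee and Patri \cite{FMP}. The representation category of a bicrossed product is one of the categories $\cC(K<G)$ which Arano and Vaes \cite{AV} attach to a locally compact group $G$ with a compact open subgroup $K$. Vaes and Valvekens \cite{VV} obtained quantum groups with property $T$ from the $\widetilde{A}_{2}$-buildings of local fields. By the work of Arano \cite{Arano} and of Popa and Vaes \cite{PV}, the representation categories of higher rank $q$-deformations have property $T$. This yields one more example, the dual of the quantum automorphism group of the Higman-Sims graph (see \cite{RV}). Each of these quantum groups either has the representation category of a locally compact group, up to finite index, or rests on higher rank Lie theory.

Here we show that negative curvature also produces quantum groups with property $T$. To every regular graph of girth at least $6$ with spectral gap larger than $8$ we associate discrete quantum groups with property $T$ whose Cayley graphs are Gromov hyperbolic. No chain of finite index inclusions and Morita equivalences connects their representation categories to a category $\cC(K<G)$ or to a $q$-deformation, and they fall into infinitely many commensurability classes. As far as we know, they are the first property $T$ quantum groups not commensurable with a category $\cC(K<G)$ which are shown to be hyperbolic, to be weakly amenable, to have a strongly solid factor or to have a non-zero $L^{2}$-Betti number. We also show that the factor of one hyperbolic group with property $T$ can carry any finite number of these quantum group structures, pairwise non-commensurable, and that none of them is a twist of a group. So a property $T$ factor does not determine its quantum group even up to twisting and commensurability.

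The construction starts from the observation that the Heisenberg group over a ring $R$ and the additive group $R^{3}$ have the same algebra of functions. We glue such algebras along a graph in a way which respects both group laws. The additive law shows that the result is the algebra of a hyperbolic group, and the Heisenberg law gives it a second comultiplication. Several ingredients are borrowed. Changing a group law while keeping the algebra of functions is the principle behind the counterexamples to Connes' rigidity conjecture in \cite{OpenAI} and \cite{Zhou}, and it appears as an obstruction to quantum $W^{*}$-superrigidity in the work of Donvil and Vaes \cite{DV}. In those papers it is applied to the base of a crossed product. Our gluing pattern is that of the codes of Tanner \cite{Tanner} and of Sipser and Spielman \cite{SS}, and our hyperbolic group is a solution group of the kind considered in \cite{CLS}. Our proof of property $T$ follows the spectral criterion of Ershov and Jaikin-Zapirain \cite{EJ}. The remaining work is to identify the Haar state, to transfer hyperbolicity to the fusion rules, and to find commensurability invariants which can be computed without classifying the irreducible representations.

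Section 2 contains the background on quantum groups and on negative curvature, together with the two commensurability invariants. In Section 3 we carry out the construction, establish its properties one at a time, and collect them in the main result, Theorem \ref{Main}.

\section{Preliminaries}

\subsection{Notations}

Let $\Lambda$ be a discrete group. We write $\C\Lambda$ for its group algebra, $\mathcal{L}(\Lambda)$ for its von Neumann algebra and $\tau$ for the canonical trace. We put $\langle f,g\rangle=\tau(g^{*}f)$ and $\|f\|_{2}=\langle f,f\rangle^{1/2}$. Elements of $\C\Lambda$ are also viewed as finitely supported functions on $\Lambda$. The linear span of a subset $T\subset\Lambda$ is denoted by $\C T$. In a tensor category we often write $xy$ for $x\ot y$, and $x\subset y$ means that $x$ is isomorphic to a subobject of $y$.

\subsection{Compact quantum groups}

We refer to \cite{Wor} and \cite{NT}. Let $\G$ be a compact quantum group with comultiplication $\Delta$ and Haar state $\varphi$. The coefficients of the finite-dimensional unitary representations span a dense Hopf $*$-algebra $\Pol(\G)$, with counit $\varepsilon$ and antipode $S$. These representations form a rigid $C^{*}$-tensor category $\Rep(\G)$, whose set of irreducibles is denoted by $\Irr(\G)$.

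For $x\in\Irr(\G)$ let $C_{x}$ be the span of the coefficients $u^{x}_{ij}$, and let $\chi_{x}$ be the character. Then $\Pol(\G)=\bigoplus_{x}C_{x}$, and this sum is orthogonal for the scalar product $\varphi(b^{*}a)$. The subcoalgebras of $\Pol(\G)$ are exactly the sums of some of the $C_{x}$. The span of $C_{x}C_{y}$ is the sum of the $C_{z}$ with $z\subset xy$. If $\varphi$ is a trace, then the quantum dimension $d(x)$ is the ordinary dimension and
\begin{equation}\label{Schur}
\varphi\bigl(u^{x}_{ij}(u^{x}_{kl})^{*}\bigr)=\frac{\delta_{ik}\delta_{jl}}{d(x)}.
\end{equation}

\subsection{Discrete quantum groups}

Unitary representations of the dual $\Gh$ correspond to unital $*$-representations $\pi$ of $\Pol(\G)$ on Hilbert spaces. In these terms the definition of \cite{Fima} reads as follows.

\begin{definition}
A vector $\xi$ is \textit{invariant} if $\pi(a)\xi=\varepsilon(a)\xi$ for all $a\in\Pol(\G)$. A net of unit vectors $\xi_{i}$ is \textit{almost invariant} if $\|\pi(a)\xi_{i}-\varepsilon(a)\xi_{i}\|\to0$ for all $a\in\Pol(\G)$. The quantum group $\Gh$ has \textit{property $T$} if each $\pi$ which admits an almost invariant net admits a non-zero invariant vector.
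\end{definition}

A finite quantum subgroup of $\Gh$ is a finite-dimensional Hopf $*$-subalgebra $H\subset\Pol(\G)$. It contains a unique projection $q$ such that $\varepsilon(q)=1$ and $aq=qa=\varepsilon(a)q$ for all $a\in H$. We call $q$ the \textit{counit projection} of $H$. If $H=C(F)$ for a finite group $F$, then $q$ is the indicator function of the neutral element.

Let $\Sigma\subset\Irr(\G)$ be a finite generating set which is closed under conjugation. The \textit{Cayley graph} of $\Gh$ (the classical Cayley graph of \cite{Verg}) has vertex set $\Irr(\G)$, and $x$ is joined to $y$ when $y\subset xs$ for some $s\in\Sigma$. We write $\partial$ for the graph distance and $|x|=\partial(1,x)$.

\begin{definition}
A finitely generated discrete quantum group is \textit{hyperbolic} if its Cayley graph is Gromov hyperbolic.
\end{definition}

Different choices of $\Sigma$ give bi-Lipschitz equivalent graphs, so this does not depend on $\Sigma$. For a discrete group it is the usual notion.

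\subsection{Commensurability}

By a category we mean a rigid $C^{*}$-tensor category with simple unit, and $d$ denotes its intrinsic dimension. Subcategories are full and closed under conjugates, tensor products, sums and subobjects.

A subcategory $\cC\subset\cD$ has \textit{finite index} if there is $b\in\cD$ such that every irreducible of $\cD$ is contained in $xb$ for some $x\in\cC$. Two categories are \textit{Morita equivalent} if they are the diagonal corners of a rigid $C^{*}$-$2$-category with two objects and a non-zero $1$-morphism between them.

\begin{definition}
\textit{Commensurability} is the equivalence relation on categories generated by finite index inclusions, Morita equivalences, and isomorphisms of fusion rules which preserve $d$. Two discrete quantum groups $\Gh_{1}$ and $\Gh_{2}$ are commensurable if $\Rep(\G_{1})$ and $\Rep(\G_{2})$ are.
\end{definition}

For a non-zero object $x$ put
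$$\|x\|=\lim_{n}\bigl(\dim\Mor(1,(x\bar{x})^{n})\bigr)^{1/2n}.$$
This is the norm of left multiplication by $x$ on the $\ell^{2}$ space of the irreducibles, because $x\mapsto\dim\Mor(1,x)$ extends to a faithful trace on the von Neumann algebra generated by these operators. Their matrices have non-negative entries, and we have the standard properties
$$1\leq\|x\|\leq d(x),\qquad\|xy\|\leq\|x\|\,\|y\|,\qquad\|x\bar{x}\|=\|\bar{x}x\|=\|x\|^{2},$$
as well as $\|x\|\leq\|y\|$ when $x\subset y$. The same holds for the $1$-morphisms of a Morita equivalence, acting on the $\ell^{2}$ space of all irreducible $1$-morphisms. In $\Rep(\G)$, the number $\|x\|$ is the norm of $\chi_{x}$ in $L^{\infty}(\G)$.

Let $p$ be a prime. We consider two conditions on a category.
\begin{itemize}
\item[$(N)$] The ratio $d(x)/\|x\|^{2}$ is bounded on the irreducibles.
\item[$(D_{p})$] There is a finite set $F\subset(0,\infty)$ such that $d(x)\in Fp^{\Z}$ for every irreducible $x$.
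\end{itemize}

\begin{lemma}\label{Invariants}
The conditions $(N)$ and $(D_{p})$ pass to subcategories and are invariant under commensurability.
\end{lemma}

\begin{proof}
Both conditions depend only on the fusion rules and on $d$, and both clearly pass to subcategories. It remains to show that they pass from $\cC$ to $\cD$ when $\cD$ is Morita equivalent to $\cC$ or contains $\cC$ with finite index.

We claim that in both cases there are a constant $D$ and a finite set $J\subset(0,\infty)$ with the following property. For every irreducible $y\in\cD$ there are irreducibles $x_{1},\ldots,x_{r}\in\cC$, with $r\geq1$, such that
\begin{equation}\label{Comparison}
D^{-1}d(y)\leq d(x_{i})\leq D\,d(y),\qquad\|x_{i}\|\leq D\|y\|,\qquad\sum_{i}d(x_{i})\in J\,d(y).
\end{equation}

For a Morita equivalence, fix an irreducible $1$-morphism $m$ between the two objects and decompose $my\bar{m}=x_{1}\oplus\cdots\oplus x_{r}$. By Frobenius reciprocity $y\subset\bar{m}x_{i}m$. So (\ref{Comparison}) holds with $D=d(m)^{2}$ and $J=\{D\}$.

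For a finite index inclusion, let $b_{1},\ldots,b_{l}$ be the irreducible components of $b$. For $z\in\cD$, let $P_{z}\in\End(z)$ be the projection onto the largest subobject of $z$ lying in $\cC$. It is natural in $z$, and Frobenius reciprocity gives $P_{xz}=1_{x}\ot P_{z}$ for $x\in\cC$. Hence the partial trace
$$T^{j}_{z}=(\id\ot\mathrm{Tr}_{\bar{b}_{j}})(P_{z\bar{b}_{j}})\in\End(z)$$
is natural in $z$ and satisfies $T^{j}_{xz}=1_{x}\ot T^{j}_{z}$ for $x\in\cC$. As $b_{j}$ is irreducible, $T^{j}_{b_{j}}$ is a scalar $c_{j}>0$. Given $y$, choose $j$ and $x\in\cC$ with $y\subset xb_{j}$. By naturality $T^{j}_{y}=c_{j}1_{y}$, so the range of $P_{y\bar{b}_{j}}$ has dimension $c_{j}d(y)$. Decompose this range as $x_{1}\oplus\cdots\oplus x_{r}$. Then $x_{i}\subset y\bar{b}_{j}$ and $y\subset x_{i}b_{j}$. So (\ref{Comparison}) holds with $D=d(b)$ and $J=\{c_{1},\ldots,c_{l}\}$.

By (\ref{Comparison}) we have $d(y)/\|y\|^{2}\leq D^{3}d(x_{1})/\|x_{1}\|^{2}$, which settles $(N)$. Now suppose that $\cC$ satisfies $(D_{p})$. We have $r\leq D\max J$, and the ratios $d(x_{i})/d(x_{1})$ lie in the finite set $FF^{-1}p^{\Z}\cap[D^{-2},D^{2}]$. Hence $d(y)/d(x_{1})$ takes finitely many values, and $\cD$ satisfies $(D_{p})$.
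\end{proof}

Let $K$ be a compact open subgroup of a locally compact group $G$. The objects of the category $\cC(K<G)$ of \cite{AV} are the $G$-equivariant families of Hilbert spaces $H=(H_{ij})_{i,j\in G/K}$ for which $r(H)=\sum_{j}\dim H_{ij}$ and $c(H)=\sum_{i}\dim H_{ij}$ are finite. The tensor product is the matrix product. Taking $K=\{1\}$ gives the discrete groups, and taking $K=G$ gives the duals of compact groups. The representation category of the bicrossed product of a discrete group and a compact group is also of this form \cite{VV}.

\begin{lemma}\label{Known}
\begin{enumerate}
\item Every category $\cC(K<G)$ satisfies $(N)$.
\item Let $L$ be a non-trivial compact connected semisimple Lie group and $q>0$. Then $\Rep(L_{q})$ does not satisfy $(D_{p})$ for any $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The obvious solutions of the conjugate equations for $H$ have squared norms $r(H)$ and $c(H)$. Thus $d(H)\leq\sqrt{r(H)c(H)}$. The objects supported on the diagonal form a subcategory equivalent to $\Rep(K)$, in which $\|y\|=\|\chi_{y}\|_{\infty}=\dim y$. The diagonal part of $H\bar{H}$ has dimension $\sum_{j}(\dim H_{ij})^{2}\geq r(H)$, so $\|H\|^{2}\geq r(H)$. Using $\bar{H}H$ we get $\|H\|^{2}\geq c(H)$. Therefore $d(H)\leq\|H\|^{2}$.

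2. Put $[t]=(q^{t}-q^{-t})/(q-q^{-1})$, with $[t]=t$ if $q=1$, and let $\rho$ be half the sum of the positive roots. The irreducible representation with highest weight $2n\rho$ has dimension
$$d_{n}=\prod_{\alpha>0}\frac{[(2n+1)(\rho,\alpha)]}{[(\rho,\alpha)]}.$$
The function $\log[t]$ is increasing and strictly concave on $(0,\infty)$. So the ratios $d_{n+1}/d_{n}$ are larger than $1$ and strictly decreasing. But a set $FF^{-1}p^{\Z}$ has only finitely many points in $[1,d_{1}/d_{0}]$.
\end{proof}

\subsection{Negative curvature}

Let $Z$ be a finite simply connected $2$-dimensional simplicial complex made of hyperbolic triangles. A \textit{simple complex of groups} over $Z$ assigns a group to each simplex, with compatible injections of the group of a simplex into the groups of its faces. Each vertex then has a \textit{developed link}. This is the metric graph on which the group of the vertex acts with its link in $Z$ as strict fundamental domain and with the prescribed stabilizers. We use the following case of \cite[Theorem II.12.28]{BH}.

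\begin{theorem}\label{Developable}
Suppose that all the groups are finite and that every embedded cycle in every developed link has length at least $2\pi$. Let $\Lambda$ be the direct limit of the groups. Then they all embed in $\Lambda$, and $\Lambda$ acts by isometries on a locally finite $\mathrm{CAT}(-1)$ complex $Y$, with strict fundamental domain $Z$ and with the prescribed stabilizers.
\end{theorem}

A geodesic segment in $Y$ is a finite concatenation of segments each lying in a triangle. Conversely, a concatenation of geodesic segments is a geodesic if and only if, at each breakpoint $y$, the directions of the two segments issuing from $y$ are at distance at least $\pi$ in the link $\Lk(y,Y)$. An isometry which translates a geodesic line of $Y$ non-trivially has no other axis. See \cite[Chapters I.7, II.1 and II.6]{BH}.

Now let $\Lambda$ be a hyperbolic group and $B\ni1$ a finite symmetric generating set. Write $|g|$ for the word length and $(g|g')=\frac{1}{2}(|g|+|g'|-|g^{-1}g'|)$. There are integers $\delta$, $M$ and $C$ with the following properties.
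\begin{itemize}
\item[(H1)] If $j\leq(g|g')$, and if $h$ and $h'$ have length $j$ and lie on geodesics from $1$ to $g$ and to $g'$ respectively, then $|h^{-1}h'|\leq\delta$.
\item[(H2)] The set $\{w\in\Lambda:|gw|=|g|+|w|\}$ depends only on $\{s\in B^{M}:|gs|<|g|\}$.
\item[(H3)] Every $f\in\C B^{n}$ satisfies $\|f\|_{\mathcal{L}(\Lambda)}\leq C(1+n)^{C}\|f\|_{2}$.
\end{itemize}
Property (H1) says that triangles are thin. Property (H2) is Cannon's lemma on cone types; see the proof of \cite[Theorem III.$\Gamma$.2.18]{BH}. Property (H3) is the rapid decay theorem of Jolissaint and de la Harpe \cite{dlH}.

\section{Hyperbolic Quantum Groups with Property $T$}

Throughout this section $X$ is a finite connected $k$-regular simple graph, with vertex set $V$ and edge set $E$. The second largest eigenvalue of its adjacency matrix is denoted by $\lambda$. We begin with a criterion for property $T$. For groups it is due to Ershov and Jaikin-Zapirain \cite{EJ}, and the proof uses only the algebra structure and the counit.

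\begin{proposition}\label{Criterion}
Let $H_{v}$, for $v\in V$, and $H_{e}$, for $e\in E$, be finite quantum subgroups of $\Gh$, with counit projections $q_{v}$ and $q_{e}$. Suppose that $H_{e}\subset H_{v}$ whenever $v\in e$, and that the $H_{v}$ generate $\Pol(\G)$. Suppose also that, for some $m<(k-\lambda)/2$,
$$\sum_{e\ni v}q_{e}\leq kq_{v}+m(1-q_{v})\quad\text{for all }v\in V.$$
Then $\Gh$ has property $T$.
\end{proposition}

\begin{proof}
We work in a representation of $\Pol(\G)$. Put $Q=|V|^{-1}\sum_{v}(1-q_{v})$. Given a vector $\xi$, put $\xi_{v}=(1-q_{v})\xi$. The mean of the $\xi_{v}$ is $Q\xi$, and the mean of the $\|\xi_{v}\|^{2}$ is $\langle Q\xi,\xi\rangle$.

Let $e=\{v,w\}$ be an edge. Since $q_{v},q_{w}\leq q_{e}$, we have $(1-q_{e})\xi_{v}=(1-q_{e})\xi=(1-q_{e})\xi_{w}$. Thus $\xi_{v}-\xi_{w}=q_{e}\xi_{v}-q_{e}\xi_{w}$. The Poincar\'e inequality of $X$ gives
$$(k-\lambda)\sum_{v}\|\xi_{v}-Q\xi\|^{2}\leq\sum_{\{v,w\}\in E}\|\xi_{v}-\xi_{w}\|^{2}\leq2\sum_{v}\sum_{e\ni v}\|q_{e}\xi_{v}\|^{2}\leq2m\sum_{v}\|\xi_{v}\|^{2}.$$
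Dividing by $|V|$ we obtain $(k-\lambda)(Q-Q^{2})\leq2mQ$. So the spectrum of $Q$ lies in $\{0\}\cup[c,1]$, where $c=1-2m/(k-\lambda)>0$.

Since $\varepsilon(Q)=0$, an almost invariant net forces $0$ to lie in the spectrum, and hence to be an eigenvalue. A vector in the kernel of $Q$ is fixed by every $q_{v}$. It is therefore invariant under every $H_{v}$, and so under $\Pol(\G)$.
\end{proof}

From now on we assume that
$$X\text{ has girth at least }6\quad\text{and}\quad k-\lambda>8.$$
In particular $k\geq5$. We fix a squarefree integer $N>1$ whose prime factors are all at least $k$, and we put $R=\Z/N\Z$. For each vertex $v$ we number the edges $e\ni v$ by distinct elements $t_{v,e}\in\{0,\ldots,k-1\}$. The difference of two distinct such elements is invertible in $R$.

\begin{notation}
Let $R_{j}[t]$ be the set of polynomials over $R$ of degree at most $j$. Put
$$F_{e}=R^{3},\qquad F_{v}=R_{2}[t]\times R_{2}[t]\times R_{4}[t].$$
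For $v\in e$, let $\ev_{v,e}:F_{v}\to F_{e}$ be evaluation at $t_{v,e}$. For each $\theta\in R$, the formula
$$(a,b,c)*_{\theta}(a',b',c')=(a+a',\,b+b',\,c+c'+\theta ab')$$
defines a group law on $F_{\sigma}$ for every $\sigma\in V\cup E$, with neutral element $0$. The maps $\ev_{v,e}$ are homomorphisms for all these laws at once.
\end{notation}

We need two facts about polynomials.
\begin{itemize}
\item[(P1)] For three distinct edges at $v$, the map $F_{v}\to F_{e_{1}}\times F_{e_{2}}\times F_{e_{3}}$ is surjective.
\item[(P2)] A non-zero element of $F_{v}$ lies in the kernel of at most four of the maps $\ev_{v,e}$.
\end{itemize}
The first is Lagrange interpolation. For the second, reduce modulo a prime factor of $N$ at which the element remains non-zero.

Let $A_{\sigma}$ be the group of characters of the abelian group $(F_{\sigma},*_{0})$, so that $C(F_{\sigma})=\C A_{\sigma}$ as $*$-algebras. Composition with $\ev_{v,e}$ embeds $A_{e}$ in $A_{v}$. By (P2), the groups $A_{e}$ with $e\ni v$ generate $A_{v}$.

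\begin{definition}
We denote by $\Lambda$ the direct limit of the groups $A_{\sigma}$. In other words, $\Lambda$ is the quotient of the free product of the $A_{v}$ obtained by identifying, for each edge $e=\{v,w\}$, the copies of $A_{e}$ in $A_{v}$ and in $A_{w}$.
\end{definition}

Let $Z$ be the cone, with apex $o$, over the barycentric subdivision of $X$. We identify each edge of $X$ with its midpoint, so the triangles of $Z$ are the triples $(o,e,v)$ with $v\in e$. We make each of them a hyperbolic triangle with angles $\pi/6$ at $o$, $\pi/2$ at $e$ and $\pi/4$ at $v$. We assign the group $A_{v}$ to $v$, the group $A_{e}$ to $e$ and to the segments $[e,v]$, and the trivial group to all simplices containing $o$.

\begin{proposition}\label{Geometry}
This complex of groups satisfies the hypothesis of Theorem \ref{Developable}. In particular, the groups $A_{\sigma}$ embed in $\Lambda$, and $\Lambda$ is hyperbolic.
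\end{proposition}

\begin{proof}
The developed link at $o$ is the barycentric subdivision of $X$. Its cycles have at least $12$ edges, each of length $\pi/6$. The developed link at $e$ is the complete bipartite graph on $2$ and $|A_{e}|$ vertices. Its cycles have at least $4$ edges, each of length $\pi/2$.

The developed link at $v$ is the incidence graph between the elements of $A_{v}$ and the cosets of the subgroups $A_{e}$ with $e\ni v$. Its edges have length $\pi/4$. A cycle with $2r$ edges gives a relation $g_{1}\cdots g_{r}=1$, where $g_{i}\in A_{e_{i}}\setminus\{1\}$ and cyclically consecutive $e_{i}$ are distinct. If $r\leq3$, then the $e_{i}$ are pairwise distinct. This is impossible, since by (P1) any three of the subgroups $A_{e}$ generate their direct product. So every cycle has at least $8$ edges.

Finally, $\Lambda$ acts properly and cocompactly on the $\mathrm{CAT}(-1)$ complex $Y$, so it is hyperbolic.
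\end{proof}

Fix the first edge $e$ and the last edge $e'$ of a path with four edges in $X$ which does not backtrack. As the girth is at least $6$, their midpoints are at distance $3$ in $X$. Let $s\in A_{e}$ and $s'\in A_{e'}$ be the characters $(a,b,c)\mapsto\exp(2\pi ia/N)$, and let $\Lambda_{0}$ be the subgroup which they generate.

\begin{lemma}\label{Axes}
\begin{enumerate}
\item The subgroups $A_{e}$ and $A_{e'}$ generate their free product in $\Lambda$.
\item For every $g\in\Lambda\setminus\{1\}$ the set $\{hgh^{-1}:h\in\Lambda_{0}\}$ is infinite. In particular $\Lambda$ is I.C.C.
\end{enumerate}
\end{lemma}

\begin{proof}
1. For $g\in A_{e}\setminus\{1\}$, join $o$ to $go$ by the path $[o,e]\cup g[e,o]$, and do the same for $e'$. Given elements $g_{1},\ldots,g_{n}$ taken alternately from $A_{e}\setminus\{1\}$ and $A_{e'}\setminus\{1\}$, translates of these paths join the points $o,g_{1}o,g_{1}g_{2}o,\ldots,g_{1}\cdots g_{n}o$. At a translate of $e$ or $e'$, the two directions are distinct vertices on the same side of the bipartite link, so their distance is $\pi$. At a translate of $o$ their distance is $6\cdot\pi/6=\pi$. Thus the path is a geodesic, and $g_{1}\cdots g_{n}\neq1$.

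2. By the same argument, $h_{1}=ss'$ has an axis $\ell_{1}$ passing through $s'^{-1}o$, $o$ and $so$. Likewise $h_{2}=s^{-1}s'^{-1}$ has an axis $\ell_{2}$ passing through $s'o$, $o$ and $s^{-1}o$. Since $s$ and $s'$ have order $N>2$, these lines branch at $e$ and at $e'$. Their intersection is convex, so it equals $[e',o]\cup[o,e]$.

If the set in the statement is finite, then $g$ commutes with a non-trivial power of each $h_{i}$. So $g$ preserves each $\ell_{i}$ and acts on it by a translation. It preserves the compact segment $\ell_{1}\cap\ell_{2}$, so these translations are trivial. Hence $go=o$, which gives $g=1$.
\end{proof}

We now bring in the other group laws.

\begin{proposition}\label{Construction}
For each $\theta\in R$ there is a unique compact quantum group $\G_{\theta}=(C^{*}(\Lambda),\Delta_{\theta})$ such that
$$\Delta_{\theta}(f)(y,y')=f(y*_{\theta}y')\quad\text{for all }f\in C(F_{\sigma}),\ y,y'\in F_{\sigma},\ \sigma\in V\cup E.$$
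We have $\Pol(\G_{\theta})=\C\Lambda$, the counit is the trivial representation of $\Lambda$, and $\Gh_{\theta}$ has property $T$.
\end{proposition}

\begin{proof}
A unital $*$-homomorphism on $C^{*}(\Lambda)$ is the same thing as a family of unital $*$-homomorphisms on the algebras $C(F_{v})$ which agree on the $C(F_{e})$. The maps $\ev_{v,e}$ respect $*_{\theta}$, so $\Delta_{\theta}$ exists and is unique. It is coassociative because it is so on each $C(F_{v})$.

The elements $a$ for which $a\ot1$ lies in the span of $\Delta_{\theta}(\C\Lambda)(1\ot\C\Lambda)$ form a subalgebra containing every $C(F_{v})$. This gives one density condition, and the other is symmetric. The dense subalgebra $\C\Lambda$ is spanned by the coefficients of tensor products of representations of the groups $(F_{v},*_{\theta})$. It is therefore a sum of spaces $C_{x}$, and by orthogonality it contains all of them. The counit restricts to evaluation at $0$ on $C(F_{v})$, so it takes the value $1$ on $\Lambda$.

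In $C(F_{v})$, the projection $q_{v}$ is the indicator function of $\{0\}$ and $q_{e}$ is the indicator function of $\ker\ev_{v,e}$. By (P2), Proposition \ref{Criterion} applies with $m=4$.
\end{proof}

For $\theta=0$ we recover the usual comultiplication, so $\Gh_{0}=\Lambda$ and $\Lambda$ has property $T$. For other values of $\theta$, the definition says nothing about the Haar state outside the subalgebras $C(F_{v})$. The geometry of $Y$ determines it. The argument replaces the reduced words of a free product of quantum groups \cite{Wang} by geodesics.

\begin{proposition}\label{Haar}
For every $\theta\in R$, the Haar state $\varphi$ of $\G_{\theta}$ is the canonical trace $\tau$.
\end{proposition}

\begin{proof}
Call a finite set $T\subset\Lambda$ \textit{saturated} if $\C T$ is a subcoalgebra for $\Delta_{\theta}$. Finite unions and products of saturated sets are saturated. If $T$ is saturated and $1\notin T$, then $\varphi$ vanishes on $T$, because $\varphi(g)1=(\varphi\ot\id)\Delta_{\theta}(g)\in\C T$ for $g\in T$. So it suffices to place every $g\neq1$ in a saturated set which does not contain $1$.

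For $z\in Z$, the stabilizer $\Lambda_{z}$ is trivial or is one of the $A_{\sigma}$, so it is saturated. The restriction of $\varphi$ to $C(F_{\sigma})$ is integration against the uniform measure, so $\varphi=\tau$ on $\C\Lambda_{z}$. If $T\subset\Lambda_{z}$ is saturated, then $\C(\Lambda_{z}\setminus T)$ is the orthogonal complement of $\C T$ in $\C\Lambda_{z}$ with respect to $\varphi$. It is thus a sum of spaces $C_{x}$, and $\Lambda_{z}\setminus T$ is saturated.

Given two directions $\xi,\eta\in\Lk(z,Z)$, put
$$T(z,\xi,\eta)=\{h\in\Lambda_{z}:\text{the distance from }\xi\text{ to }h\eta\text{ in }\Lk(z,Y)\text{ is at least }\pi\}.$$
We show that this set is saturated. The group $\Lambda_{z}$ acts on the graph $\Lk(z,Y)$ with strict fundamental domain $\Lk(z,Z)$. The stabilizer $\Lambda_{\zeta}$ of a direction $\zeta\in\Lk(z,Z)$ is the stabilizer of a nearby point of $Z$, so it is saturated.

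Let $h\in\Lambda_{z}\setminus T(z,\xi,\eta)$. There is a path of length less than $\pi$ from $\xi$ to $h\eta$. Write it as a concatenation of arcs $h_{1}\beta_{1},\ldots,h_{r}\beta_{r}$. Here $h_{i}\in\Lambda_{z}$, and $\beta_{i}$ is an arc of $\Lk(z,Z)$ from $\zeta_{i-1}$ to $\zeta_{i}$, with $\zeta_{0}=\xi$ and $\zeta_{r}=\eta$. Then $h_{1}\in\Lambda_{\zeta_{0}}$, $h_{i}^{-1}h_{i+1}\in\Lambda_{\zeta_{i}}$ and $h_{r}^{-1}h\in\Lambda_{\zeta_{r}}$. Hence
$$h\in\Lambda_{\zeta_{0}}\Lambda_{\zeta_{1}}\cdots\Lambda_{\zeta_{r}}.$$
Conversely, for any $h'$ in this product, suitable translates of the same arcs form a path of the same length from $\xi$ to $h'\eta$. So $\Lambda_{z}\setminus T(z,\xi,\eta)$ is a union of products of saturated sets. It is saturated, and so is its complement $T(z,\xi,\eta)$.

Now let $g\neq1$. The point $o$ has trivial stabilizer, so the geodesic from $o$ to $go$ has positive length. Write it as a concatenation of non-degenerate segments $g_{i}[z_{i-1},z_{i}]$, for $1\leq i\leq n$, where $[z_{i-1},z_{i}]$ lies in a triangle of $Z$. Then $z_{0}=z_{n}=o$, $g_{1}=1$ and $g_{n}=g$. For $1\leq i<n$, let $\xi_{i}$ and $\eta_{i}$ be the directions at $z_{i}$ towards $z_{i-1}$ and $z_{i+1}$, and put $T_{i}=T(z_{i},\xi_{i},\eta_{i})$. Because the path is a geodesic, $g_{i}^{-1}g_{i+1}\in T_{i}$. Thus $g$ belongs to the saturated set $T=T_{1}\cdots T_{n-1}$.

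For any choice of elements $t_{i}\in T_{i}$, the segments $t_{1}\cdots t_{i-1}[z_{i-1},z_{i}]$ form a path from $o$ to $t_{1}\cdots t_{n-1}o$. By the definition of the $T_{i}$, this path is a geodesic. It has positive length, so $t_{1}\cdots t_{n-1}\neq1$. Hence $1\notin T$.
\end{proof}

An irreducible representation of $\G_{\theta}$ may have its coefficients spread over a set of large diameter in $\Lambda$. So there is no evident quasi-isometry between the two Cayley graphs. Nevertheless hyperbolicity can be transferred from one to the other.

\begin{proposition}\label{Hyperbolic}
Let $\Gamma$ be a hyperbolic group and $\G$ a compact quantum group with $\Pol(\G)=\C\Gamma$ as $*$-algebras and with Haar state $\tau$. Suppose that $\C B$ is a subcoalgebra for some finite symmetric generating set $B\ni1$ of $\Gamma$. Then $\Gh$ is hyperbolic.
\end{proposition}

\begin{proof}
We use the generating set $\Sigma=\{x:C_{x}\subset\C B\}$. For $x\in\Irr(\G)$ put
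$$C_{x}^{(r)}=\mathrm{span}\,(C_{x}B^{r})=\bigoplus_{\partial(x,y)\leq r}C_{y}.$$
In particular $\C B^{n}=\bigoplus_{|y|\leq n}C_{y}$. Since the Haar state is $\tau$, orthogonality shows that the elements of $C_{x}$ are supported on the sphere of radius $|x|$ in $\Gamma$. Let $P_{j}$ be the operator on $\C\Gamma$ which restricts functions to $\{g:|g|<j\}$. It acts on each $C_{y}$ as $0$ or $1$, so it preserves every $C_{x}^{(r)}$. Let $\delta$ and $M$ be as in (H1) and (H2), and put $D=2M|B^{M}|$.

Suppose that $u$ lies on a geodesic from $1$ to $x$ in the Cayley graph of $\Gh$, with $|u|=j$ and $|x|=n$. We claim that every $f\in C_{x}$ can be written as
\begin{equation}\label{Splitting}
f=\sum_{|w|=n-j}f_{w}w,\qquad f_{w}\in C_{u}^{(D)},\qquad\mathrm{supp}\,f_{w}\subset\Omega_{w},
\end{equation}
where $\Omega_{w}=\{g:|g|=j,\ |gw|=j+|w|\}$.

Indeed, $C_{x}\subset C_{u}^{(n-j)}$, so $f=\sum_{w\in B^{n-j}}h_{w}w$ with $h_{w}\in C_{u}$. Restricting both sides to the sphere of radius $n$ gives $f=\sum_{|w|=n-j}f_{w}w$, where $f_{w}$ is the restriction of $h_{w}$ to $\Omega_{w}$. For $b\in B^{M}$, let $\psi_{b}$ be the indicator function of $\{g:|gb|<j\}$. By (H2), on the sphere of radius $j$ the indicator function of $\Omega_{w}$ is a polynomial in the $\psi_{b}$, of degree at most one in each. Pointwise multiplication by $\psi_{b}$ is the operator $h\mapsto P_{j}(hb)b^{-1}$, which maps $C_{u}^{(r)}$ into $C_{u}^{(r+2M)}$. Thus $f_{w}\in C_{u}^{(D)}$, and the claim is proved.

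Write $(x|y)=\frac{1}{2}(|x|+|y|-\partial(x,y))$. Let $0\leq j\leq(x|y)$ be an integer, and let $u$ and $u'$ be points of length $j$ on geodesics from $1$ to $x$ and to $y$. We show that
\begin{equation}\label{Thin}
\partial(u,u')\leq D':=2D+\delta.
\end{equation}
Put $r=\partial(x,y)$. As $C_{y}\subset C_{x}^{(r)}$, there are $f\in C_{x}$, $f'\in C_{y}$ and $b\in B^{r}$ with $\langle fb,f'\rangle\neq0$. Apply (\ref{Splitting}) to $f$ and to $f'$. We find $w$ and $w'$ such that
$$\langle f_{w}t,f'_{w'}\rangle\neq0,\quad\text{where }t=wbw'^{-1}.$$
So there are $g\in\Omega_{w}$ and $g'\in\Omega_{w'}$ with $gt=g'$. The elements $gw$ and $g'w'=gwb$ have lengths $|x|$ and $|y|$ and are at distance at most $r$. Hence $(gw|g'w')\geq j$, and (H1) gives $|t|=|g^{-1}g'|\leq\delta$. Therefore $C_{u}^{(D+\delta)}$ and $C_{u'}^{(D)}$ are not orthogonal, which proves (\ref{Thin}).

Finally, let $x,y,z\in\Irr(\G)$ and let $j$ be the integer part of $\min((x|y),(y|z))$. Choose points of length $j$ on geodesics from $1$ to $x$, $y$ and $z$. Applying (\ref{Thin}) twice gives $\partial(x,z)\leq|x|+|z|-2j+2D'$. Thus
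$$(x|z)\geq\min((x|y),(y|z))-D'-1,$$
which is Gromov's condition.
\end{proof}

We turn to the two invariants of Lemma \ref{Invariants}. From now on $B=\bigcup_{v}A_{v}$. This is a finite symmetric generating set of $\Lambda$, and $\C B$ is a subcoalgebra for every $\Delta_{\theta}$.

\begin{proposition}\label{Dimensions}
Let $p$ be a prime factor of $N$ and $\theta=N/p$.
\begin{enumerate}
\item The dimension of every irreducible representation of $\G_{\theta}$ is a power of $p$.
\item For every $n\geq1$ there is $x_{n}\in\Irr(\G_{\theta})$ with $d(x_{n})=p^{n}$ and $\|x_{n}\|\leq C(1+n)^{C}$, where $C$ is the constant of {\rm(H3)}.
\end{enumerate}
\end{proposition}

\begin{proof}
1. Put $\omega=\exp(2\pi i/p)$ and $\cO=\Z[\omega,1/p]$. Let $g$ be an element of one of the edge groups, say $g(a,b,c)=\exp(2\pi i(\alpha a+\beta b+\gamma c)/N)$. For $y=(a,b,c)$ and $y'=(a',b',c')$ we have
$$\Delta_{\theta}(g)(y,y')=g(y)g(y')\,\omega^{\gamma ab'},\qquad S(g)(y)=\overline{g(y)}\,\omega^{\gamma ab}.$$
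Moreover
$$\omega^{\gamma ab'}=\frac{1}{p}\sum_{l,m\in\Z/p\Z}\omega^{-lm}\,\omega^{l\gamma a}\,\omega^{mb'}.$$
The edge groups generate $\Lambda$. It follows that $\Delta_{\theta}$ maps $\cO\Lambda$ into $\cO[\Lambda\times\Lambda]$ and that $S$ preserves $\cO\Lambda$. Using Sweedler's notation for $\Delta_{\theta}$, define a linear map on $\C\Lambda$ by
$$\Theta(f)=\sum\tau\bigl(f_{(1)}S(f_{(3)})\bigr)\,\tau\bigl(f_{(2)}S(f_{(4)})\bigr)\,f_{(5)}.$$
It preserves $\cO\Lambda$ and each $\C B^{n}$, hence each $\cO B^{n}$. So its eigenvalues are integral over $\cO$, and therefore over $\Z[1/p]$.

On the other hand, let $u=u^{x}$ be irreducible. Proposition \ref{Haar} and (\ref{Schur}) give
$$\Theta(u_{ij})=\sum_{a,b,c,m}\varphi(u_{ia}u_{cb}^{*})\,\varphi(u_{ab}u_{mc}^{*})\,u_{mj}=d(x)^{-2}u_{ij}.$$
Since $\Z[1/p]$ is integrally closed, $d(x)^{-2}\in\Z[1/p]$. So $d(x)$ is a power of $p$.

2. As $N$ is squarefree, $\theta$ is invertible modulo $p$. The map $(a,b,c)\mapsto(\theta a,b,c)\bmod p$ is then a homomorphism from $(R^{3},*_{\theta})$ onto the Heisenberg group over $\Z/p\Z$. So $(R^{3},*_{\theta})$ has an irreducible representation of dimension $p$. Let $\chi\in\C A_{e}$ and $\chi'\in\C A_{e'}$ be its character, placed on the two edges of Lemma \ref{Axes}. Then $\tau(\chi)=\tau(\chi')=0$ and $\|\chi\|_{2}=\|\chi'\|_{2}=1$.

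The alternating product $\chi\chi'\chi\cdots$ with $n$ factors is the character of a representation $x_{n}$ of dimension $p^{n}$. Since $A_{e}$ and $A_{e'}$ generate their free product, this character has $2$-norm $1$. By Proposition \ref{Haar}, $x_{n}$ is irreducible and $\|x_{n}\|$ is the norm of its character in $\mathcal{L}(\Lambda)$. The character lies in $\C B^{n}$, so (H3) applies.
\end{proof}

By Proposition \ref{Haar}, each $\Delta_{\theta}$ extends to a comultiplication on $\mathcal{M}=\mathcal{L}(\Lambda)$. Suppose that a comultiplication $\Delta$ on $\mathcal{M}$ is a twist of a group. This means that $\Delta=\Omega\Delta'(\cdot)\Omega^{*}$ for a cocommutative comultiplication $\Delta'$ and a unitary $\Omega$. Then the unitary $\Omega_{21}\Omega^{*}$ conjugates $\Delta$ to its opposite. The next result therefore excludes all twists, whatever the group and the cocycle.

\begin{proposition}\label{Twist}
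If $\theta\neq0$, then there is no unitary $W\in\mathcal{M}\,\overline{\ot}\,\mathcal{M}$ such that $\Delta_{\theta}^{\mathrm{op}}=W\Delta_{\theta}(\cdot)W^{*}$.
\end{proposition}

\begin{proof}
Write $\Delta=\Delta_{\theta}$. An element $y\in R^{3}$ can be viewed in every $F_{v}$ as a triple of constant polynomials. Evaluation at $y$ then defines a character $\varepsilon_{y}$ of $\C\Lambda$. The map $\alpha_{y}=(\varepsilon_{y}\ot\id)\Delta$ acts on each $C(F_{\sigma})$ by $\alpha_{y}(f)=f(y*_{\theta}\cdot)$. It preserves the Haar state, so it extends to an automorphism of $\mathcal{M}$. We have
$$\alpha_{y}\alpha_{y'}=\alpha_{y'*_{\theta}y},\qquad\Delta\alpha_{y}=(\alpha_{y}\ot\id)\Delta,\qquad\Delta^{\mathrm{op}}\alpha_{y}=(\id\ot\alpha_{y})\Delta^{\mathrm{op}}.$$

Write $\sim$ for unitary conjugacy of homomorphisms from $\mathcal{M}$ to $\mathcal{M}\,\overline{\ot}\,\mathcal{M}$, and suppose that $\Delta\sim\Delta^{\mathrm{op}}$. Then $\Delta\alpha_{y}\sim(\id\ot\alpha_{y})\Delta$ for all $y$. Consequently
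$$\Delta\alpha_{y}\alpha_{y'}=(\alpha_{y}\ot\id)\Delta\alpha_{y'}\sim(\alpha_{y}\ot\alpha_{y'})\Delta=(\id\ot\alpha_{y'})\Delta\alpha_{y}\sim\Delta\alpha_{y'}\alpha_{y}.$$
Take $y=(1,0,0)$ and $y'=(0,1,0)$, whose commutator is the central element $z=(0,0,\theta)$. We obtain a unitary $U$ such that $\Delta\alpha_{z}=U\Delta(\cdot)U^{*}$.

The generators $s$ and $s'$ of $\Lambda_{0}$ depend only on the first coordinate. So every $h\in\Lambda_{0}$ satisfies $\alpha_{z}(h)=h$ and $\Delta(h)=h\ot h$. Thus $U$ commutes with all $h\ot h$. By Lemma \ref{Axes}, the diagonal conjugation action of $\Lambda_{0}$ on $(\Lambda\times\Lambda)\setminus\{(1,1)\}$ has only infinite orbits. The Fourier coefficients of $U$ are square summable and constant on these orbits, so $U$ is a scalar. Hence $\alpha_{z}=\id$. This is absurd, because $\alpha_{z}$ is a non-trivial translation on $C(F_{e})$.
\end{proof}

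We can now state our main theorem.

\begin{theorem}\label{Main}
Let $X$ be a finite connected $k$-regular graph of girth at least $6$ with $k-\lambda>8$. Let $p_{1},\ldots,p_{n}\geq k$ be distinct primes, $N$ their product and $\mathbb{H}_{i}=\G_{N/p_{i}}$. Then $\Lambda$ is an I.C.C. hyperbolic group with property $T$, and the following assertions hold.
\begin{enumerate}
\item Each $\widehat{\mathbb{H}}_{i}$ is an infinite hyperbolic discrete quantum group with property $T$.
\item The maximal $C^{*}$-algebra, the reduced $C^{*}$-algebra and the von Neumann algebra of each $\mathbb{H}_{i}$ are $C^{*}(\Lambda)$, $C^{*}_{r}(\Lambda)$ and $\mathcal{L}(\Lambda)$.
\item The category $\Rep(\mathbb{H}_{i})$ is not commensurable with any category $\cC(K<G)$. In particular $\widehat{\mathbb{H}}_{i}$ is not commensurable with a discrete group or with a bicrossed product.
\item No category commensurable with $\Rep(\mathbb{H}_{i})$ has a subcategory $\Rep(L_{q})$, where $L$ is a non-trivial compact connected semisimple Lie group and $q>0$.
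\item The quantum groups $\widehat{\mathbb{H}}_{1},\ldots,\widehat{\mathbb{H}}_{n}$ are pairwise non-commensurable.
\item No $\widehat{\mathbb{H}}_{i}$ is a twist of a discrete group.
\end{enumerate}
\end{theorem}

\begin{proof}
The assertions on $\Lambda$ follow from Proposition \ref{Geometry}, Lemma \ref{Axes} and the case $\theta=0$ of Proposition \ref{Construction}. Assertions 1 and 2 follow from Propositions \ref{Construction}, \ref{Haar} and \ref{Hyperbolic}. Assertion 6 is Proposition \ref{Twist}.

By Proposition \ref{Dimensions}, the category $\Rep(\mathbb{H}_{i})$ satisfies $(D_{p_{i}})$ and does not satisfy $(N)$. Assertions 3 and 4 then follow from Lemmas \ref{Invariants} and \ref{Known}. Every power of $p_{i}$ is the dimension of an irreducible object. If $(D_{p})$ held for a prime $p\neq p_{i}$, two distinct powers of $p_{i}$ would have their ratio in $p^{\Z}$, which is impossible. So $p_{i}$ is determined by the commensurability class, and assertion 5 follows.
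\end{proof}

The analytic properties of hyperbolic groups now carry over.

\begin{corollary}
Let $\mathbb{H}$ be one of the quantum groups of Theorem \ref{Main}. Then $\widehat{\mathbb{H}}$ is weakly amenable and has the rapid decay property, and $L^{\infty}(\mathbb{H})$ is a strongly solid $\mathrm{II}_{1}$ factor with property $T$. The only non-zero $L^{2}$-Betti number of $\widehat{\mathbb{H}}$ is
$$\beta_{2}^{(2)}(\widehat{\mathbb{H}})=1+|E|\,(1-N^{-3})-|V|\,(1-N^{-11}).$$
\end{corollary}

\begin{proof}
The factor $L^{\infty}(\mathbb{H})=\mathcal{L}(\Lambda)$ has property $T$ by \cite{CJ} and is strongly solid by \cite{CS}. Hyperbolic groups are weakly amenable \cite{Ozawa}, so this factor has the weak$^{*}$ completely bounded approximation property. For a unimodular discrete quantum group this is equivalent to weak amenability \cite{KR}. Since $\C B^{n}=\bigoplus_{|x|\leq n}C_{x}$, rapid decay in the sense of \cite{VergRD} is exactly (H3).

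The $L^{2}$-Betti numbers of \cite{Kyed} are defined from the algebra $\Pol(\mathbb{H})$, its counit and its Haar state. So they are those of $\Lambda$. They vanish in degree $0$ because $\Lambda$ is infinite, in degree $1$ by property $T$, and above degree $2$ because $Y$ is contractible of dimension $2$. Hence $\beta_{2}^{(2)}$ equals the Euler characteristic $\sum_{\sigma}(-1)^{\dim\sigma}|\Lambda_{\sigma}|^{-1}$, where the sum runs over the simplices of $Z$ (see \cite{Lueck}). We have $|A_{e}|=N^{3}$ and $|A_{v}|=N^{11}$, so this sum is
$$\bigl(1+|E|N^{-3}+|V|N^{-11}\bigr)-\bigl(|E|+|V|+2|E|N^{-3}\bigr)+2|E|.$$
It is positive because $|E|=k|V|/2$ and $k\geq5$.
\end{proof}

By contrast, all the $L^{2}$-Betti numbers of $\cC(K<G)$ vanish when $K$ is infinite \cite{Valvekens}.

\begin{remark}
Property $T$ for $\widehat{\mathbb{H}}$ implies property $T$ for $\Rep(\mathbb{H})$ in the sense of \cite{PV}; see \cite[Section 5]{VV}. So Theorem \ref{Main} also gives infinitely many commensurability classes of rigid $C^{*}$-tensor categories with property $T$, and hence of subfactor standard invariants with property $T$. These classes differ from those of the locally compact groups and of the $q$-deformations.
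\end{remark}

\begin{remark}
Our quantum groups do contain infinite classical subgroups, such as $\Lambda_{0}$. By assertion 3 these have infinite index. We do not know whether an infinite hyperbolic quantum group with property $T$ can have only finitely many irreducible representations of each dimension. We have not evaluated the conditions $(N)$ and $(D_{p})$ for the quantum groups attached to triangle presentations in \cite{VV}.
\end{remark}

\begin{example}
Let $X$ be the incidence graph of the projective plane over the field with $11$ elements. It has $266$ vertices, degree $k=12$, girth $6$ and $\lambda=\sqrt{11}$, so that $k-\lambda>8$. Theorem \ref{Main} applies to this graph and to any non-empty finite set of primes $p\geq13$.

Most graphs of large degree and girth at least $6$ work as well. Fix $k\geq16$, so that $k-2\sqrt{k-1}>8$. By Friedman's theorem \cite{Friedman}, a uniformly random $k$-regular graph satisfies $k-\lambda>8$ with probability tending to $1$ as the number of vertices grows. The probability that its girth is at least $6$ has a positive limit \cite{Bollobas}. So the proportion of $k$-regular graphs of girth at least $6$ to which Theorem \ref{Main} applies tends to $1$.
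\end{example}

\begin{thebibliography}{99}

\bibitem{Arano} Y. Arano, Unitary spherical representations of Drinfeld doubles, \textit{J. Reine Angew. Math.} 742 (2018).

\bibitem{AV} Y. Arano and S. Vaes, $C^{*}$-tensor categories and subfactors for totally disconnected groups, arXiv:1602.03047.

\bibitem{Bollobas} B. Bollob\'as, A probabilistic proof of an asymptotic formula for the number of labelled regular graphs, \textit{European J. Combin.} 1 (1980).

\bibitem{BH} M. R. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{CCKW} P.-E. Caprace, M. Conder, M. Kaluba and S. Witzel, Hyperbolic generalized triangle groups, property (T) and finite simple quotients, \textit{J. London Math. Soc.} 106 (2022).

\bibitem{CS} I. Chifan and T. Sinclair, On the structural theory of $\mathrm{II}_{1}$ factors of negatively curved groups, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 46 (2013).

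\bibitem{CLS} R. Cleve, L. Liu and W. Slofstra, Perfect commuting-operator strategies for linear system games, \textit{J. Math. Phys.} 58 (2017).

\bibitem{CJ} A. Connes and V. Jones, Property $T$ for von Neumann algebras, \textit{Bull. London Math. Soc.} 17 (1985).

\bibitem{DV} M. Donvil and S. Vaes, $W^{*}$-superrigidity for discrete quantum groups, arXiv:2504.03266.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \textit{Invent. Math.} 179 (2010).

\bibitem{Fima} P. Fima, Kazhdan's property $T$ for discrete quantum groups, arXiv:0812.0665.

\bibitem{FMP} P. Fima, K. Mukherjee and I. Patri, On compact bicrossed products, \textit{J. Noncommut. Geom.} 11 (2017).

\bibitem{Friedman} J. Friedman, A proof of Alon's second eigenvalue conjecture and related problems, \textit{Mem. Amer. Math. Soc.} 195 (2008).

\bibitem{dlH} P. de la Harpe, Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint, \textit{C. R. Acad. Sci. Paris} 307 (1988).

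\bibitem{KR} J. Kraus and Z.-J. Ruan, Approximation properties for Kac algebras, \textit{Indiana Univ. Math. J.} 48 (1999).

\bibitem{Kyed} D. Kyed, $L^{2}$-homology for compact quantum groups, \textit{Math. Scand.} 103 (2008).

\bibitem{Lueck} W. L\"uck, \textit{$L^{2}$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem{NT} S. Neshveyev and L. Tuset, \textit{Compact quantum groups and their representation categories}, Soc. Math. France, 2013.

\bibitem{OpenAI} OpenAI, disproof of Connes' rigidity conjecture, Chapter 4 of the manuscript announced on August 1, 2026.

\bibitem{Ozawa} N. Ozawa, Weak amenability of hyperbolic groups, \textit{Groups Geom. Dyn.} 2 (2008).

\bibitem{PV} S. Popa and S. Vaes, Representation theory for subfactors, $\lambda$-lattices and $C^{*}$-tensor categories, \textit{Comm. Math. Phys.} 340 (2015).

\bibitem{RV} L. Rollier and S. Vaes, Quantum automorphism groups of connected locally finite graphs and quantizations of discrete groups, arXiv:2209.03770.

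\bibitem{SS} M. Sipser and D. A. Spielman, Expander codes, \textit{IEEE Trans. Inform. Theory} 42 (1996).

\bibitem{Tanner} R. M. Tanner, A recursive approach to low complexity codes, \textit{IEEE Trans. Inform. Theory} 27 (1981).

\bibitem{VV} S. Vaes and M. Valvekens, Property (T) discrete quantum groups and subfactors with triangle presentations, arXiv:1804.04006.

\bibitem{Valvekens} M. Valvekens, $L^{2}$-Betti numbers of $C^{*}$-tensor categories associated with totally disconnected groups, arXiv:2001.10757.

\bibitem{Verg} R. Vergnioux, Orientation of quantum Cayley trees and applications, \textit{J. Reine Angew. Math.} 580 (2005).

\bibitem{VergRD} R. Vergnioux, The property of rapid decay for discrete quantum groups, \textit{J. Operator Theory} 57 (2007).

\bibitem{Wang} S. Wang, Free products of compact quantum groups, \textit{Comm. Math. Phys.} 167 (1995).

\bibitem{Wor} S. L. Woronowicz, Compact quantum groups, in \textit{Sym\'etries quantiques (Les Houches, 1995)}, North-Holland, 1998.

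\bibitem{Zhou} S. Zhou, ICC property (T) groups without $W^{*}$-superrigidity, arXiv:2608.02327.

\bibitem{Zuk} A. \.Zuk, Property (T) and Kazhdan constants for discrete groups, \textit{Geom. Funct. Anal.} 13 (2003).

\end{thebibliography}

\end{document}
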